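\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Cr}{{\rm cr}}
\newcommand{\dd}{{\cal D}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\adj}{{\rm adj}}
\newcommand{\fl}[1]{\bigl\lfloor #1\bigr\rfloor}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\title{The crossing numbers of $K_{m,n}$ and $K_n$\\ on surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the plane, the crossing numbers of $K_n$ and $K_{m,n}$ are given by the formulas $Z(n)$ of Harary and Hill and $Z(m,n)$ of Zarankiewicz. On the orientable surface of large genus $g$, only their order of magnitude has been known, and only for part of the range of $g$. In this paper we determine both numbers asymptotically. We prove that
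\[
\frac{\Cr_g(K_n)}{Z(n)}=\Bigl(\frac{4}{\pi^2}+o(1)\Bigr)\frac{\log^2\min\{g,n^2/g\}}{g}
\]
whenever $g\to\infty$ and $g=o(n^2)$, and we prove the corresponding formula for $K_{m,n}$. We also find the optimal Crossing Lemma on these surfaces: if $L:=\log\bigl(eg/(n+g)^2\bigr)\to\infty$, then the least crossing number of a graph with $n$ vertices and $e$ edges is $(1+o(1))\,e^2L^2/(4\pi^2g)$. The same methods give the asymptotic crossing number of every dense graph, and of random graphs.
\end{abstract}

{\bf Keywords:} crossing number, graphs on surfaces, Crossing Lemma, integer partitions, hyperbolic surfaces

{\bf AMS Subject Classification:} 05C10, 05C62, 05C80, 57K20, 68R10

\section{Introduction}

Let $S_g$ be the closed orientable surface of genus $g$. The {\em crossing number} $\Cr_g(G)$ of a simple graph $G$ is the least number of crossing points in a drawing of $G$ on $S_g$. Thus $\Cr_0(G)$ is the usual crossing number. A drawing is {\em good} if its edges are simple arcs, any two of which meet at most once (at a common end or at a crossing), and no three edges pass through one crossing. On every surface, the usual exchange of subarcs shows that the minimum is attained by a good drawing.

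Throughout, $e$ denotes a number of edges, and logarithms are natural.

\subsection{Drawings of $K_{m,n}$ and $K_n$ in the plane}

The conjectures of Zarankiewicz and of Harary and Hill state that $\Cr_0(K_{m,n})$ and $\Cr_0(K_n)$ equal
\[
Z(m,n):=\fl{\tfrac m2}\fl{\tfrac{m-1}2}\fl{\tfrac n2}\fl{\tfrac{n-1}2}
\quad\hbox{and}\quad
Z(n):=\tfrac14\fl{\tfrac n2}\fl{\tfrac{n-1}2}\fl{\tfrac{n-2}2}\fl{\tfrac{n-3}2}.
\]
For many years, progress was measured by the asymptotic ratios between the crossing numbers and these values. For $2$-page drawings, de Klerk and Pasechnik~\cite{dKP} used semidefinite programming to show that the ratio is at least $0.9253$ for $K_n$, and is $1$ for $K_{7,n}$ and $K_{8,n}$. \'Abrego et al.~\cite{AAFRS} then settled the $2$-page problem for $K_n$. Proofs of both conjectures in full were released by OpenAI in September 2026~\cite{OAI}; see also~\cite{Balko}. We shall not use these results.

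\subsection{Drawings of $K_{m,n}$ and $K_n$ on surfaces}

The same questions have been studied on other surfaces since the work of Guy, Jenkyns and Schaer on the torus~\cite{GJ,GJS}. Moon~\cite{Moon} showed that a random geodesic drawing of $K_n$ on the round sphere has $(1+o(1))Z(n)$ crossings on average, and Elkies~\cite{Elkies} examined such drawings on the torus and the projective plane. On the projective plane they are not asymptotically optimal~\cite{AMRSS}.

For general $g$, Shahrokhi, S\'ykora, Sz\'ekely and Vrt'o~\cite{SSSV1,SSSV2} extended the Crossing Lemma to $S_g$. If $e\ge\max\{8n,64g\}$, their lower bound has order $e^3/n^2$ for $g\le n^2/e$, and order $e^2/g$ for larger $g$. The best drawings of $K_n$ from that period have $O(n^4\log^2g/g)$ crossings, and the logarithms were conjectured to be unnecessary (see~\cite{HMP} for the history).

Hubard, de Mesmay and Parlier~\cite{HMP} disproved that conjecture. Using circle packings, they showed that
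\begin{equation}\label{eq:hmp}
\Cr_g(G)\ge B(\varepsilon)\,\frac{e^2\log^2g}{g}
\qquad\hbox{if}\qquad
e\ge10^6\max\{n^{3/2},\,ng,\,n^2/g^{1/2-\varepsilon}\}.
\end{equation}
For complete graphs their constant is $10^{-4}$, and the hypothesis confines $g$ to a small multiple of $n$, whereas $K_n$ has crossings until $g$ is about $n^2/12$. They left two problems open: to find the exact constants, and to describe how the least crossing number changes as $e$ varies relative to $n$ and $g$.

\subsection{Main results}

Our first result gives the exact constant for $K_n$ and $K_{m,n}$. For $K_n$ it covers all $g$ with $1\ll g\ll n^2$.

\begin{theorem}\label{thm:complete}
If $\min\{g,n^2/g\}\to\infty$, then
\begin{equation}\tag{A}
\frac{\Cr_g(K_n)}{Z(n)}=\Bigl(\frac4{\pi^2}+o(1)\Bigr)\frac{\log^2\min\{g,n^2/g\}}{g}.
\end{equation}
If $\min\{g,m,n,mn/g\}\to\infty$, then
\begin{equation}\tag{B}
\frac{\Cr_g(K_{m,n})}{Z(m,n)}=\Bigl(\frac4{\pi^2}+o(1)\Bigr)\frac{\log^2\min\{g,m,n,mn/g\}}{g}.
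\end{equation}
\end{theorem}

Our second result is the Crossing Lemma, with its optimal constant, throughout the range $n^2/e\ll g\ll e$.

\begin{theorem}\label{thm:general}
Let $e\le\binom n2$, put
\[
L:=\log\frac{eg}{(n+g)^2},\qquad L^*:=\log\frac{n^2g}{(n+g)^2},
\]
and suppose that $L\to\infty$. Then every graph $G$ with $n$ vertices and $e$ edges satisfies
\begin{equation}\tag{C}
(1-o(1))\,\frac{(eL)^2}{4\pi^2g}\ \le\ \Cr_g(G)\ \le\ (1+o(1))\,\frac{(eL^*)^2}{4\pi^2g}.
\end{equation}
For all such $n,e,g$, the lower bound is attained by some graph. If also $e\ge g\log g$, then the upper bound is attained by almost all graphs with $n$ labelled vertices and $e$ edges.
\end{theorem}

If $e\ge cn^2$ for a constant $c>0$, then $L^*=L+O(1)$ and the two sides of (C) agree. Thus, in large genus, the crossing number of a dense graph is asymptotically determined by its numbers of vertices and edges. The lower bound in (C) extends (\ref{eq:hmp}), for large $g$, to the whole range above. Its constant is $1/(4\pi^2)=0.0253\ldots$

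The lower bounds are elementary. The matching drawings are random drawings on hyperbolic surfaces, and they use the spectral gap theorem of Magee, Puder and van Handel~\cite{MPvH}.

\subsubsection*{Outline of this paper}
In Section~\ref{sec:code} we encode a system of arcs on a surface with boundary by integer partitions, whose total size is controlled by the number of crossings. In Section~\ref{sec:gather} we turn a drawing into such a system while creating few boundary components. These two ingredients give the lower bounds in Section~\ref{sec:lower}. In Section~\ref{sec:hyp} we analyze the random drawings. Theorems~\ref{thm:complete} and~\ref{thm:general} are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}, and Section~\ref{sec:remarks} contains some concluding remarks.

\section{Encoding a system of arcs by partitions}\label{sec:code}

The bounds for $2$-page drawings in~\cite{dKP} start from the fact that two edges on one page cross if their ends alternate. We apply this criterion in the universal cover of a surface with boundary, as is customary for curves on surfaces~\cite{CL}.

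\subsection{Ports, skeletons and routes}

Let $g\ge1$, and let $\Sigma$ be obtained from $S_g$ by removing the interiors of one or more disjoint closed discs. Fix $p$ disjoint closed intervals on $\partial\Sigma$, at least one on each boundary circle, and call them {\em ports}. A {\em system of arcs} is a finite family of simple arcs in $\Sigma$, in general position, whose ends lie on ports. If the system has $f$ arcs and $K$ crossings, and $D$ is the largest number of ends on one port, then its {\em weight} is
\begin{equation}\label{eq:weight}
W:=\pi\sqrt{(4g+3p)(K+fD)}.
\end{equation}

A {\em skeleton} is a graph $Y\subset\Sigma$ that is a deformation retract of $\Sigma$, has one leaf on each port, is otherwise in the interior of $\Sigma$, and has all its other vertices of degree $3$. Loops and multiple edges are allowed. The number of cubic vertices is
\begin{equation}\label{eq:t}
t=p-2\chi(\Sigma)\le 4g+3p.
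\end{equation}
If its ends may slide within their ports, an oriented arc is homotopic to a unique non-backtracking walk between leaves of $Y$. We call this walk its {\em route}. A route may be trivial, that is, of length $0$.

The length bound in the next lemma is needed only for random graphs.

\begin{lemma}\label{lem:skeleton}
Every system of arcs has a skeleton in which all routes have length $O\bigl((f+K+g+p)^3\bigr)$.
\end{lemma}

\begin{proof}
Extend the graph formed by $\partial\Sigma$ and the arcs to a triangulation of $\Sigma$ in which the ports are paths. By Euler's formula this can be done with $N=O(f+K+g+p)$ triangles. Gluing the triangles along a spanning tree of the dual graph presents $\Sigma$ as a polygon with $N+2$ sides, some of which are identified in pairs. Choose a side on $\partial\Sigma$ outside the ports, and retract the polygon onto its other sides. Then $\Sigma$ deformation retracts onto a graph that contains the ports, and each edge of the triangulation is homotopic to a walk of length at most $N+1$ in this graph.

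Push the graph into the interior and attach each port by a pendant edge. Prune all other leaves, suppress the vertices of degree $2$, and expand those of degree more than $3$ into cubic trees. The result is a skeleton in which the routes have length $O(N^3)$.
\end{proof}

\subsection{The code of a numbering}

Fix a skeleton, orient the arcs, and let $d_i$ be the number of arcs that terminate at port $i$. A {\em numbering} assigns the numbers $1,\ldots,d_i$ to these arcs, for every $i$. Thus each arc occupies a {\em slot} $(i,j)$ with $1\le j\le d_i$. By the inequality $d!\ge(d/3)^d$ and convexity, the number of numberings is
\begin{equation}\label{eq:numberings}
\prod_i d_i!\ \ge\ \Bigl(\frac f{3p}\Bigr)^f.
\end{equation}

A {\em dart} is a directed edge of $Y$, and a {\em passage} is one traversal of a dart by the route of one arc. We order the passages through each dart as follows. Given two of them, follow both routes forwards. If they separate at some vertex, the one that turns left comes first. If they never separate, they reach the same leaf together and belong to different arcs, and we order them by their numbers. This is a lexicographic order, and hence linear.

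There are $3t$ darts that leave a cubic vertex. Each passage through such a dart entered that vertex either from the left or from the right. Write $0$ in the first case and $1$ in the second. Listing the passages in order gives a binary word for each of these darts. The {\em code} of the numbering consists of the $3t$ words, together with the set of slots occupied by trivial routes. An {\em inversion} of a word is a pair of positions with a $1$ before a $0$.

This is the Burrows--Wheeler transform~\cite{BW}, applied to walks in a graph. It is also closely related to the coding of Lorenz links by Birman and Williams~\cite{BiW}.

\begin{lemma}\label{lem:code}
\begin{enumerate}
\item[(i)] The code, together with the numbers $d_i$ and the graph $Y$ with its cyclic orders, determines the route in every slot.
\item[(ii)] The arcs can be oriented so that, for every numbering, the words of the code have at most $(K+fD)/2$ inversions in total.
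\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider a slot with a nontrivial route. We know its last dart, and the rank of its last passage on that dart. We now work backwards. Suppose that we know the rank of a passage on a dart $\alpha$ that leaves a cubic vertex. The word of $\alpha$ gives the preceding dart $\alpha'$, and the rank of our passage among those that go from $\alpha'$ to $\alpha$. On $\alpha'$, the passages that turn left precede those that turn right, and each of these two classes keeps its order on the next dart. The size of each class can be read from the word of that next dart. Hence we know the rank on $\alpha'$. We continue until we reach a dart that leaves a leaf.

(ii) An inversion is a pair of passages that have just merged. If they never separate, then they belong to two arcs that terminate at the same port, and these two arcs determine the inversion. There are at most $\sum_i\binom{d_i}2\le fD/2$ such inversions.

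The other inversions do not depend on the numbering. Given one of them, lift the two routes to the universal cover so that the two passages use the same dart. The lifted routes are paths in a tree. One of them joins the other from the right and later leaves it to the left. Hence they end on four distinct lifted ports, and each path separates the two ports of the other. The corresponding lifted arcs must therefore cross. Assign to the inversion the image in $\Sigma$ of one such crossing. Since arcs are simple, this is a crossing of two different arcs.

Conversely, a crossing determines a pair of lifted arcs up to deck transformations. It can be assigned to an inversion only if the two lifted routes share a segment and traverse it in the same direction. In that case the inversion is located on the first dart of the segment, so it is unique. If the arcs are oriented independently at random, the two directions agree with probability $1/2$. Some orientation therefore has at most $K/2$ inversions of this kind.
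\end{proof}

\subsection{Counting the codes}

The next estimate is the classical elementary bound for the partition function. It is the source of the constant $\pi^2$ in our lower bounds.

\begin{lemma}\label{lem:count}
Prescribe the numbers of zeros and ones in each of $3t$ binary words. For $I>0$, at most $\exp(\pi\sqrt{2tI})$ choices of the words have at most $I$ inversions in total.
\end{lemma}

\begin{proof}
For each $0$ of a word, record the number of ones before it. This gives a partition of the number of inversions, and the partition determines the word. For $\beta>0$,
\[
\log\sum_{\lambda}\exp(-\beta|\lambda|)=-\sum_{j\ge1}\log\bigl(1-\exp(-\beta j)\bigr)
=\sum_{k\ge1}\frac1{k(\exp(\beta k)-1)}\le\frac{\pi^2}{6\beta},
\]
where $\lambda$ runs over all partitions. The number of choices is thus at most $\exp\bigl(\beta I+\pi^2t/(2\beta)\bigr)$. Take $\beta=\pi\sqrt{t/(2I)}$.
\end{proof}

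\begin{proposition}\label{pro:arcs}
If any two ports, distinct or not, are joined by at most $\mu$ arcs of a system, then
\[
W\ \ge\ f\log\frac{f}{6p\mu}.
\]
\end{proposition}

\begin{proof}
Orient the arcs as in Lemma~\ref{lem:code}(ii). The numbers of zeros and ones in the words do not depend on the numbering. By Lemma~\ref{lem:count} and (\ref{eq:t}), there are at most $2^f\exp(W)$ codes. By Lemma~\ref{lem:code}(i), two numberings with the same code differ only by permuting arcs with the same route. So each code comes from at most $\mu^f$ numberings. Now use (\ref{eq:numberings}).
\end{proof}

Inequalities of this type for curves and arcs, with other constants, were obtained by Hubard and Parlier~\cite{HP} using hyperbolic geometry. The related problem of counting curves by their self-intersections was studied by Aougab and Souto~\cite{AS}.

\section{From a drawing to a system of arcs}\label{sec:gather}

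A drawing becomes a system of arcs if we remove a small disc around every vertex. This creates at least $n$ ports, whereas (\ref{eq:weight}) gives the right constant only if $p$ is much smaller than $g$. We shall instead gather the vertices at a few places, and show that this creates few new crossings.

To treat $K_n$ and $K_{m,n}$ together, call $G$ an {\em $(m,n)$-graph} if $V(G)=A\cup B$, where $|A|\le m$, $|B|\le n$, and every edge has one end in $A$ and the other in $B$. The sets $A$ and $B$ may overlap, so every graph with $n$ vertices is an $(n,n)$-graph.

A {\em model} of a graph is a system of arcs, with one arc for each edge, together with a set $V_i$ of vertices for each port $i$. We require that the arc of an edge $uv$ join ports $i$ and $j$ with $u\in V_i$ and $v\in V_j$. The sets $V_i$ may overlap.

\begin{lemma}\label{lem:gather}
For every $\delta\in(0,1)$ there is a constant $C_\delta$ with the following property. Suppose that an $(m,n)$-graph with $e\ge1$ edges has a good drawing on $S_g$ with $K$ crossings, in which every edge is crossed at least $M$ times, for an integer $M\ge1$. Then some subgraph with at least $(1-\delta)e$ edges has a model such that:
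\begin{enumerate}
\item[(i)] there are at most $(1+\delta)K+4eM$ crossings;
\item[(ii)] there are at most $C_\delta\,e/M$ ports, each with at most $2M$ ends;
\item[(iii)] $|V_i\cap A|\le2+mM/e$ and $|V_i\cap B|\le2+nM/e$ for every port $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Splitting the vertices.} Replace each vertex of degree $d$ by $\lceil d/M\rceil$ nearby {\em copies}, each of which takes at most $M$ consecutive edges. This creates no crossings. There are at most $m+2e/M$ copies of vertices of $A$, and at most $n+2e/M$ copies of vertices of $B$.

{\em Choosing the hubs.} Put $\rho:=\lceil\delta K/(2e)\rceil$, and cut the edges into pieces with at most $\rho$ crossings each. We need at most $e+2K/\rho\le5e/\delta$ pieces. Select each piece independently with probability $q:=\min\{1,\log(8/\delta)/M\}$.

For each copy $v$, fix an edge at $v$ and consider the first $M$ crossings along it. Since the drawing is good, these involve $M$ different edges, and hence $M$ different pieces. Call $v$ {\em lost} if none of these pieces is selected. This happens with probability at most $\delta/8$, so the expected number of edges with a lost end is at most $\delta e/4$. By Markov's inequality, there is a selection of at most $10qe/\delta$ pieces for which at most $\delta e$ edges have a lost end.

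Place a point, called a {\em hub}, next to each selected piece. Every copy that is not lost can be joined to a hub by a curve that crosses the drawing at most $M+\rho$ times. Indeed, we run alongside its fixed edge up to a selected piece, cross that piece if necessary, and then run alongside the piece.

{\em Moving the copies.} Keep one hub in each face that contains a hub, and take a breadth-first forest of the dual graph rooted at these faces. Every copy that is not lost is incident with a face of depth at most $M+\rho$. Draw the forest on $S_g$, with these copies attached as leaves. In a thin neighbourhood of the forest, the paths from the copies to the roots can be replaced by pairwise disjoint curves. Each of them crosses the drawing at most $M+\rho$ times, and ends on the boundary of a small disc around a hub.

Delete the edges with a lost end, and the copies that are left without edges. Slide every remaining copy along its curve, with its edges following in parallel, and separate the ends of these edges slightly on the boundary of the disc. The added parts of the edges do not cross one another. So the number of crossings is at most
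\[
K+2e(M+\rho)\le(1+\delta)K+4eM.
\]
Remove the interiors of the discs that have received a copy. If an edge now crosses itself, cut out its loops, which creates no crossings. This proves (i).

{\em Forming the ports.} Go once around each boundary circle and collect consecutive copies into groups. Close a group as soon as it has at least $M$ ends, or at least $1+mM/e$ copies from $A$, or at least $1+nM/e$ copies from $B$. Each of the three rules closes at most $2e/M$ groups, and each circle has at most one unfinished group. Every group becomes a port, and $V_i$ is the set of vertices with a copy in group $i$. Then (iii) holds, and so does (ii) with $C_\delta=6+10\delta^{-1}\log(8/\delta)$.
\end{proof}

\section{The lower bounds}\label{sec:lower}

Throughout this section, $G$ is an $(m,n)$-graph with $e$ edges, and
\begin{equation}\label{eq:L}
L:=\log\frac{eg}{(m+g)(n+g)},\qquad L^*:=\log\frac{mng}{(m+g)(n+g)}.
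\end{equation}
For $m=n$ this agrees with Theorem~\ref{thm:general}. We consider any sequence of graphs and genera for which $L\to\infty$. Since $e\le mn$, the quantities $L^*$, $g$, $m$, $n$ and $e/g$ then tend to infinity as well.

\subsection{Reduction to models}

We start from a form of the bound in~\cite{SSSV1,SSSV2}, and include the standard sampling proof.

\begin{lemma}\label{lem:sssv}
If an $(m,n)$-graph $H$ has $f$ edges and $fg\ge96(m+g)(n+g)$, then $\Cr_g(H)\ge f^2/(768g)$.
\end{lemma}

\begin{proof}
Assign each vertex of $A\cap B$ at random to just one of the two sets. This gives a subgraph with $f'\ge f/4$ edges for which $A$ and $B$ are disjoint. Take a good drawing of this subgraph with $K$ crossings. By hypothesis we can choose $\alpha\le g/(m+g)$ and $\beta\le g/(n+g)$ with $\alpha\beta=24g/f'$. Keep the vertices of $A$ and of $B$ independently, with probabilities $\alpha$ and $\beta$. A graph with $v$ vertices that embeds in $S_g$ has at most $3v+6g$ edges. Taking expectations,
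\[
(\alpha\beta)^2K\ \ge\ \alpha\beta f'-3\alpha m-3\beta n-6g\ \ge\ 12g.
\]
Hence $K\ge f'^2/(48g)$.
\end{proof}

For a constant $C\ge1$, a {\em $C$-model in $G$} is a model of a subgraph with at least $e/C$ edges that has at most $Cg$ ports, at most $Ce/g$ ends on each port, and
\[
|V_i\cap A|\le C(1+m/g),\qquad |V_i\cap B|\le C(1+n/g)\qquad\hbox{for every port }i.
\]

\begin{claim}\label{cla:reduction}
Let $\Lambda\to\infty$. Suppose that, for every constant $C$, every $C$-model in $G$ has weight at least $(1-o(1))f\Lambda$, where $f$ is its number of arcs. Then
\[
\Cr_g(G)\ge(1-o(1))\,\frac{(e\Lambda)^2}{4\pi^2g}.
\]
\end{claim}

\begin{proof}
Let $\dd$ be a good drawing of $G$ with $K=\Cr_g(G)$ crossings. For a set $F$ of edges, let $K(F)$ be the number of crossings of $\dd$ between two edges of $F$.

Given a constant $c>0$, put $M:=\lceil ce/g\rceil$. To {\em prune $F$ at level $c$}, we repeatedly delete an edge that has fewer than $M$ crossings with the edges still present. The set $F'$ of deleted edges satisfies
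\begin{equation}\label{eq:prune}
K(F')\le(M-1)|F'|<ce^2/g.
\end{equation}
If $\Omega(e)$ edges remain, then Lemma~\ref{lem:gather} applies to them, and it gives a $C$-model in $G$ for some constant $C$.

We first show that, for all constants $\delta,c>0$, and sufficiently far along the sequence,
\begin{equation}\label{eq:boot}
K(F)\ge ce^2/g\qquad\hbox{whenever }|F|\ge\delta e.
\end{equation}
Suppose that some set $F$ violates this, along a subsequence. By Lemma~\ref{lem:sssv} there is a constant $c_1>0$ such that every set of at least $\delta e/2$ edges has at least $c_1e^2/g$ crossings. Prune $F$ at level $c_1$. By (\ref{eq:prune}), fewer than $\delta e/2$ edges are deleted, so at least $\delta e/2$ remain. Lemma~\ref{lem:gather}, with parameter $1/2$, now gives a $C$-model with $O(e^2/g)$ crossings. By (\ref{eq:weight}) its weight is $O(e)$. This contradicts the hypothesis, because $\Lambda\to\infty$.

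Now fix a small $\delta>0$, and prune the whole edge set at level $c:=C_\delta/\delta$. By (\ref{eq:prune}) and (\ref{eq:boot}), at least $(1-\delta)e$ edges remain. Lemma~\ref{lem:gather} gives a $C$-model with at least $(1-\delta)^2e$ arcs, at most $\delta g$ ports, and at most $(1+\delta)K+O(e^2/g)$ crossings. Hence
\[
(1-o(1))(1-\delta)^2e\Lambda\ \le\ \pi\sqrt{(4+3\delta)\,g\,\bigl((1+\delta)K+O(e^2/g)\bigr)}.
\]
The term $O(e^2/g)$ is negligible since $\Lambda\to\infty$. As $\delta$ is arbitrary, the claim follows.
\end{proof}

\subsection{Arbitrary graphs}

\begin{proposition}\label{pro:lower}
If $L\to\infty$, then $\Cr_g(G)\ge(1-o(1))(eL)^2/(4\pi^2g)$.
\end{proposition}

\begin{proof}
Since $G$ is simple, two ports of a $C$-model are joined by at most $\mu:=2C^2(1+m/g)(1+n/g)$ arcs. As $f\ge e/C$ and $p\le Cg$, Proposition~\ref{pro:arcs} gives $W\ge f(L-O(1))$. Apply Claim~\ref{cla:reduction} with $\Lambda=L$.
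\end{proof}

\subsection{Random graphs}

\begin{proposition}\label{pro:random}
Let $m=n$, and suppose that $L\to\infty$ and $e\ge g\log g$. Let $G$ be a uniformly random graph with $n$ labelled vertices and $e$ edges. Then, with probability tending to $1$,
\[
\Cr_g(G)\ge(1-o(1))\,\frac{(eL^*)^2}{4\pi^2g}.
\]
\end{proposition}

\begin{proof}
Fix $C$ and $\varepsilon\in(0,1)$. By Claim~\ref{cla:reduction}, it suffices to show that, with probability tending to $1$, no $C$-model in $G$ has $W\le(1-\varepsilon)fL^*$. Fix $f$ with $e/C\le f\le e$, and put $s:=C(1+n/g)$. We count the graphs $H$ with $f$ edges on the given vertices that have such a model.

The bound on $W$ implies that the model has $n^{O(1)}$ crossings. Choose a skeleton as in Lemma~\ref{lem:skeleton}, so that all routes have length $n^{O(1)}$, and orient the arcs as in Lemma~\ref{lem:code}(ii). For each numbering, record the following data.
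\begin{enumerate}
\item The skeleton with its cyclic orders, the sets $V_i$, the numbers $d_i$, and the numbers of zeros and ones in each word. There are $g^{O(g)}$ choices for the skeleton, at most $(3n/s)^{sCg}$ for the sets, and $n^{O(g)}$ for the numbers. Since $g\log n=O((n+g)\log g)$, the total is $\exp\bigl(O((n+g)\log g)\bigr)$.
\item The code. By Lemma~\ref{lem:count} and (\ref{eq:t}), there are at most $2^f\exp((1-\varepsilon)fL^*)$ choices.
\item For each slot, the two ends of its edge of $H$. By Lemma~\ref{lem:code}(i) both ports are already known, so there are at most $s^{2f}$ choices.
\end{enumerate}
These data determine the edge in every slot. Hence they determine $H$, and different numberings give different data. By (\ref{eq:numberings}), the number of graphs $H$ is at most
\[
\Bigl(\frac{6Cgs^2}{f}\Bigr)^f\exp\Bigl((1-\varepsilon)fL^*+O\bigl((n+g)\log g\bigr)\Bigr).
\]
Each of them is contained in $G$ with probability at most $\bigl(e/\binom n2\bigr)^f$. Since $gs^2/n^2=C^2\exp(-L^*)$, the probability that $G$ contains one of them is at most
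\begin{equation}\label{eq:union}
\exp\Bigl(-\varepsilon fL^*+O(e)+O\bigl((n+g)\log g\bigr)\Bigr).
\end{equation}
If $g>n$, then $(n+g)\log g\le2e$. If $g\le n$, then $L^*=\log g+O(1)$ and $e/n\ge\exp(L)\to\infty$. In both cases the error terms in (\ref{eq:union}) are $o(eL^*)$. The sum of (\ref{eq:union}) over $f$ therefore tends to $0$.
\end{proof}

\section{Random drawings on a hyperbolic surface}\label{sec:hyp}

Random drawings on hyperbolic surfaces were used in~\cite{HMP} to obtain the right order of magnitude. To obtain the right constant, we need edges of length $(1+o(1))\log h$ that are evenly spread over a surface of genus $h$. We get them from a mixing estimate of the kind used by Golubev and Kamber~\cite{GK}.

\subsection{The surfaces}

We use three known facts.

{\em Spectral gap.} Let $X_0$ be a closed orientable hyperbolic surface whose first nonzero Laplace eigenvalue satisfies $\lambda_1(X_0)\ge1/4$. Then $\lambda_1$ of a uniformly random cover of degree $k$ tends to $1/4$ in probability as $k\to\infty$, and in particular the cover is connected with high probability~\cite[Theorem~1.2]{MPvH}. The Bolza surface has genus $2$ and $\lambda_1>3$~\cite{Jenni}, and its connected covers of degree $h-1$ have genus $h$. So for every large $h$ there is a hyperbolic surface $X$ of genus $h$ with $\lambda_1(X)\ge1/4-o(1)$ and injectivity radius greater than $2r$, where $r>0$ is an absolute constant. Its area is $|X|=4\pi(h-1)$.

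{\em Spherical means.} Let $R_T$ be the operator on $L^2(X)$ that averages a function over the endpoints of the geodesics of length $T$ from a point. It multiplies an eigenfunction with eigenvalue $s(1-s)$ by
\[
\varphi_s(T)=\frac1\pi\int_0^\pi(\cosh T-\sinh T\cos\theta)^{-s}\,d\theta=\varphi_{1-s}(T);
\]
see~\cite[Introduction, \S4]{Helgason}. In particular, the operators $R_T$ are self-adjoint and commute.

Fix $\sigma\in(0,1/2)$. For large $h$, every nonzero eigenvalue has $\sigma\le{\rm Re}\,s\le1-\sigma$. Since $\varphi_s(T)$ is convex in real $s$, it follows that $|\varphi_s(T)|\le\varphi_\sigma(T)$. Also, $\cosh T-\sinh T\cos\theta\ge\exp(T)\sin^2(\theta/2)$. Hence the norm of $R_T$ on functions of mean zero satisfies
\begin{equation}\label{eq:decay}
\|R_T\|_0=O(\exp(-\sigma T)),
\end{equation}
with a constant that depends only on $\sigma$.

{\em Crofton's formula.} Consider a geodesic segment of length $T$ whose initial point and direction are uniformly random. The expected number of its crossings with a fixed piecewise geodesic curve of length $\ell$ is
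\begin{equation}\label{eq:crofton}
\frac{2T\ell}{\pi|X|};
\end{equation}
see~\cite{Santalo}.

\subsection{The drawings}

Let $\ind(G)$ and $\adj(G)$ be the numbers of unordered pairs of independent edges and of adjacent edges of $G$.

\begin{lemma}\label{lem:upper}
For every $\varepsilon>0$ there is a constant $C$ such that, for all sufficiently large $h$ and all graphs $G$,
\[
\Cr_h(G)\le(1+\varepsilon)\,\frac{\log^2h}{2\pi^2h}\,\ind(G)+C\,\adj(G).
\]
\end{lemma}

\begin{proof}
It suffices to prove this for small $\varepsilon$, with $1+O(\varepsilon)$ in place of $1+\varepsilon$. Put $T:=(1+\varepsilon)\log h$, and choose $\sigma<1/2$ with $2\sigma(1+\varepsilon)>1$.

A {\em walk} from $x\in X$ consists of two geodesic steps. The short step goes to a uniformly random point of the disc of radius $r$ around $x$. The long step has length $T$ and a uniformly random direction. The endpoint has density $k(x,\cdot)=R_Tb_x$, where $b_x$ is the uniform density on the disc. Averaging over discs is a mixture of the operators $R_u$, so $k$ is symmetric. Since $\|b_x\|_2=O(1)$, (\ref{eq:decay}) gives
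\begin{equation}\label{eq:mix}
|X|\cdot\bigl\|k(x,\cdot)-|X|^{-1}\bigr\|_2^2=O\bigl(h\exp(-2\sigma T)\bigr)=o(1),
\end{equation}
uniformly in $x$.

Call a pair $(x,y)$ {\em typical} if $k(x,y)\ge(1-\varepsilon)/|X|$. By (\ref{eq:mix}) and Chebyshev's inequality, a random pair is typical with probability $1-o(1)$. A {\em double walk} consists of two successive walks. Its endpoint has density $\langle k(x,\cdot),k(y,\cdot)\rangle$ at $y$. By (\ref{eq:mix}) and the Cauchy--Schwarz inequality, this is at least $(1-\varepsilon)/|X|$ for all $x$ and $y$.

Place the vertices of $G$ independently and uniformly on $X$, and orient the edges. Given these positions, draw the edges independently. An edge from $x$ to $y$ is a walk conditioned to end at $y$ if $(x,y)$ is typical, and is a double walk conditioned to end at $y$ otherwise. Let $\nu$ and $\nu'$ be the laws of a walk and of a double walk from a uniformly random point. By the two lower bounds on the densities, the law of an edge is at most $\nu/(1-\varepsilon)$ on the typical event, and at most $\nu'/(1-\varepsilon)$ on its complement.

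{\em Independent edges.} These are independent random curves. If the first is typical, its length is at most $T+r$. By (\ref{eq:crofton}), the event that both are typical contributes at most $2(T+r)^2/((1-\varepsilon)\pi|X|)$ to the expected number of crossings. An edge is atypical with probability $o(1)$, and given such an edge, the other one crosses it $O(T^2/|X|)$ times on average. The expected number of crossings is therefore at most
\[
(1+o(1))\,\frac{2T^2}{(1-\varepsilon)\pi|X|}\le(1+O(\varepsilon))\,\frac{\log^2h}{2\pi^2h}.
\]

{\em Adjacent edges.} Condition on the position $x$ of the common vertex. The two edges are then independent. Both endpoints are uniform under $\nu$ and $\nu'$, and reversing a path only reverses the order of its steps. So, up to a constant factor, we may replace the edges by two independent paths from $x$, each made of at most four short or long steps in uniformly random directions.

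Regard each short step as one segment, and cut each long step into segments of length $r$, the last one possibly shorter. Two segments almost surely cross at most once, and only if their initial points $y,z$ are within distance $2r$. In that case $\langle\hat b_y,\hat b_z\rangle$ is at least a positive constant, where $\hat b_y$ is the uniform density on the disc of radius $2r$ around $y$.

The initial point of the $i$-th segment of the first path is reached from $x$ by a Markov operator $P_i$, which is a product of at most four spherical means and disc averages. By (\ref{eq:decay}), $\|P_i\|_0=O(\exp(-\sigma ri))$. Define $P'_j$ similarly for the second path. All these operators commute with averaging over discs. Thus the probability that segments $i$ and $j$ cross is at most a constant times
\[
\mathbb E\,\langle\hat b_y,\hat b_z\rangle=\langle P_i\hat b_x,P'_j\hat b_x\rangle\le|X|^{-1}+O\bigl(\exp(-\sigma r(i+j))\bigr).
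\]
The sum over the $O(T^2)$ pairs $(i,j)$ is $O(1)$.

Finally, choose an outcome with at most the expected number of crossings between different edges, and cut out the loops of any edge that crosses itself.
\end{proof}

\section{Complete graphs: proof of Theorem~\ref{thm:complete}}\label{sec:proof1}

Let $G$ be $K_{m,n}$, or let $G$ be $K_n$ with $m=n$ and $A=B=V(G)$. In both cases $mn/4\le e\le mn$, and so the quantities in (\ref{eq:L}) satisfy
\[
L=L^*+O(1)=\log\min\{g,m,n,mn/g\}+O(1).
\]
For $m=n$ this minimum is $\min\{g,n^2/g\}$. Moreover, $Z(m,n)$ and $Z(n)$ are both $(1+o(1))e^2/16$. Thus (A) and (B) both say that
\begin{equation}\label{eq:goal}
\Cr_g(G)=(1+o(1))\,\frac{(eL^*)^2}{4\pi^2g}.
\end{equation}
The lower bound is Proposition~\ref{pro:lower}.

For the upper bound, we draw pieces of $G$ on separate surfaces and then join the surfaces. Fix a small $\delta>0$, and put
\[
a:=\lceil\delta g/n\rceil,\qquad b:=\lceil\delta g/m\rceil,\qquad h:=\Bigl\lfloor\frac{(1-2\delta)g}{ab}\Bigr\rfloor.
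\]
The product $ab$ is within a constant factor of $(1+g/m)(1+g/n)$. Hence $\log h=L^*+O(1)$, and in particular $h\to\infty$.

Orient every edge from $A$ to $B$ (arbitrarily for $K_n$). Give each vertex of $A$ a random row in $\{1,\ldots,a\}$, and each vertex of $B$ a random column in $\{1,\ldots,b\}$, all independently. Let $G_{ij}$ consist of the edges whose tail has row $i$ and whose head has column $j$.

Two independent edges lie in the same piece with probability $1/(ab)$. There are at most $en$ pairs with a common tail, for which the probability is $1/b$, and at most $em$ pairs with a common head, for which it is $1/a$. In $K_n$ there are also at most $en$ pairs in which the head of one edge is the tail of the other, and for these it is $1/(ab)$. Therefore
\[
\mathbb E\sum_{i,j}\ind(G_{ij})\le\frac{e^2}{2ab},\qquad
\mathbb E\sum_{i,j}\adj(G_{ij})\le\frac{3emn}{\delta g}=O\Bigl(\frac{e^2}g\Bigr).
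\]
By Lemma~\ref{lem:upper}, some choice of rows and columns has
\[
\sum_{i,j}\Cr_h(G_{ij})\le(1+\delta)\frac{e^2\log^2h}{4\pi^2abh}+O\Bigl(\frac{e^2}g\Bigr)
\le(1+O(\delta)+o(1))\,\frac{(eL^*)^2}{4\pi^2g}.
\]

Draw each piece optimally on its own copy of $S_h$. Two copies of a vertex can be merged without new crossings: remove a small disc touching each of them, and glue the two boundary circles so that the copies coincide and the surface stays orientable. This raises the total genus by at most $1$. A vertex occurs only in the pieces of its own row and its own column. So we need at most $m(b-1)+n(a-1)\le2\delta g$ merges. The resulting surface has genus at most $abh+2\delta g\le g$. Since $\delta$ is arbitrary, (\ref{eq:goal}) follows. \qed

\section{General graphs: proof of Theorem~\ref{thm:general}}\label{sec:proof2}

\subsection{Proof of (C)}

The lower bound is Proposition~\ref{pro:lower} with $m=n$. For the upper bound, take an optimal good drawing of $K_n$, and map the vertices of $G$ to those of $K_n$ by a random bijection. Only independent edges cross, so the expected number of crossings of $G$ is
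\[
\Cr_g(K_n)\,\frac{\ind(G)}{\ind(K_n)}\le\Cr_g(K_n)\,\frac{e^2/2}{3\binom n4}.
\]
By (A), the right-hand side is $(1+o(1))(eL^*)^2/(4\pi^2g)$.

\subsection{Both bounds are attained}

For the upper bound this is Proposition~\ref{pro:random}.

For the lower bound, suppose first that $e>n^2/16$. Then $L^*=L+O(1)$, and any graph will do. Otherwise put
\[
k:=\Bigl\lfloor\frac{n^2}{16e}\Bigr\rfloor,\qquad n':=\lfloor n/k\rfloor,\qquad e':=\lceil e/k\rceil,\qquad g':=\lfloor g/k\rfloor.
\]
Both $e/n$ and $eg/n^2$ are at least $\exp(L)$, so $n'$, $e'$ and $g'$ tend to infinity. Also $e/k\le(n/k)^2/16$, so that $e'\le\binom{n'}2$. Let $G$ consist of $k$ disjoint graphs, each with $n'$ vertices and at most $e'$ edges, having $e$ edges in total, together with $n-kn'$ isolated vertices. Since $16e\le n^2/k\le32e$,
\[
\log\frac{n'^2g'}{(n'+g')^2}=\log\frac{n^2g}{k(n+g)^2}+o(1)=L+O(1).
\]
Draw each of the $k$ graphs on $S_{g'}$ using the upper bound in (C), and take the connected sum of the surfaces. This gives
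\[
\Cr_g(G)\le(1+o(1))\,k\,\frac{(e'L)^2}{4\pi^2g'}=(1+o(1))\,\frac{(eL)^2}{4\pi^2g},
\]
as required. \qed

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:complete} also holds on the non-orientable surface with $c$ crosscaps, with $g$ replaced by $c/2$. For the upper bound, this surface contains $S_{\lfloor(c-1)/2\rfloor}$ with a disc removed. For the lower bound, lift a drawing to the orientable double cover $S_{c-1}$. This gives a drawing of a simple $(2m,2n)$-graph with twice as many edges and twice as many crossings, to which Proposition~\ref{pro:lower} applies.

For $g\le n$ we have $a=b=1$ in Section~\ref{sec:proof1}, so our drawing of $K_n$ has independent uniformly random vertices on a single hyperbolic surface. Random drawings in constant curvature are thus asymptotically optimal in large genus, as they are on the sphere. Almost all of our edges are geodesics apart from one step of bounded length. We have not shown that they can be replaced by shortest paths.

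Our results do not cover the two ends of the range. For fixed $g\ge1$, the value of $\lim_{n\to\infty}\Cr_g(K_n)/Z(n)$ remains unknown; Theorem~\ref{thm:complete} shows only that it is $(4/\pi^2+o(1))\log^2g/g$ as $g\to\infty$. It would also be interesting to determine the asymptotics of $\Cr_g(K_n)$ when $g/n^2$ tends to a constant between $0$ and $1/12$.

\end{document}
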